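\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\bX}{{\mathbb X}}
\newcommand{\bY}{{\mathbb Y}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sY}{\mathsf Y}
\newcommand{\Flow}{\operatorname{Flow}}
\newcommand{\Bord}{\operatorname{Bord}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\map}{\operatorname{map}}
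\newcommand{\id}{\operatorname{id}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\MUP}{\mathbf{MUP}}
\newcommand{\Thom}{\mathbf{Th}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Flow categories of derived orbifolds as module spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Abouzaid and Blumberg proved that flow categories of framed, or complex oriented, derived orbifolds form a stable $\infty$-category. We identify this category for every class of isotropy groups closed under subgroups and products. In the absence of energy, it is the category of modules over an $E_\infty$ ring spectrum: the colimit, along transfers, of the fixed points of the global sphere spectrum or of global periodic complex bordism. With Novikov coefficients, it is obtained from a category of complete modules by inverting the Novikov variable on mapping spectra. The main step is a homotopy coherent and multiplicative Pontryagin--Thom theorem for derived orbifolds.
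\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When pseudo-holomorphic spheres can bubble, the moduli spaces of Floer theory are zero loci of sections of vector bundles over orbifolds, and these sections cannot in general be made transverse. Abouzaid and Blumberg extended the flow categories of Cohen, Jones, and Segal \cite{CJS} to this setting. Their main theorem \cite[Theorem 1.6]{AB} says that flow categories of framed or complex oriented derived orbifolds form a stable $\infty$-category. They identify it in one case: for framings, with neither isotropy nor energy, it is the category of spectra \cite[Proposition 1.10]{AB}.

Hedenlund and Oldervoll \cite{HO} have since treated general tangential structures on manifolds, identifying the resulting categories with categories of twisted presheaves, and Blakey and Keenan \cite{BK} have given another coherent form of the Pontryagin--Thom isomorphism for manifolds. These results do not cover isotropy. In that case it is pointed out in \cite[\S 1.2]{AB} that even the endomorphism ring of the unit flow category has no known model apart from its definition.

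In this paper we give such a model, and we identify the whole category, allowing both isotropy and energy.

\subsection{The coefficient ring}

Fix a tangential structure $\cS\in\{\fr,U\}$, and a class $\cF$ of finite groups which is closed under isomorphisms, subgroups, and finite products. Closure under subgroups is what allows one to stabilise a derived orbifold by an arbitrary vector bundle. Let $\cO$ be the $(2,1)$-category of connected finite groupoids $BG$ and faithful functors, and let $\cO_\cF$ be its full subcategory on the groups in $\cF$.

A global spectrum $\mathbf E$ has a fixed point spectrum $\mathbf E(BG)$ for each finite group $G$, and transfers make these into a covariant functor on $\cO$. If $\mathbf E$ is a commutative ring, the external products $\mathbf E(BG)\otimes\mathbf E(BH)\to\mathbf E(BG\times BH)$ make the colimit over $\cO_\cF$ an $E_\infty$ ring. We apply this to the global sphere $\mathbf S$ and to the global form $\MUP$ of tom Dieck's periodic complex bordism:
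\begin{equation}\label{eq:R}
R^{\fr}_\cF=\colim_{BG\in\cO_\cF}\mathbf S(BG),\qquad
R^{U}_\cF=\colim_{BG\in\cO_\cF}\MUP(BG).
\end{equation}
The precise definitions are in Section \ref{sec:global}. We abbreviate $R=R^\cS_\cF$.

\subsection{Flow categories and modules}

Let $\Flow_0$ be the stable $\infty$-category of \cite{AB} with structure $\cS$, isotropy in $\cF$, and trivial energy monoid. Let $*$ be the flow category with one object and no morphisms.

\begin{thm}\label{thm:main}
The endomorphism spectrum of $*$ in $\Flow_0$ is equivalent to $R$ as an associative ring spectrum, and the Floer homotopy type $\bX\mapsto\Flow_0(*,\bX)$ is an equivalence
\[
\Flow_0\simeq\Mod_R .
\]
\end{thm}

In particular $\Flow_0$ admits a presentably symmetric monoidal structure with unit $*$. For trivial $\cF$ we recover spectra and modules over periodic complex bordism.

The framed ring has a closed form. Let $\cM_\cF$ be the space of connected finite groupoids with isotropy in $\cF$, an $E_\infty$ monoid under cartesian product. It has one component $B\Aut(BG)$ for each isomorphism class in $\cF$, whose only homotopy groups are $\pi_1=\operatorname{Out}(G)$ and $\pi_2=Z(G)$.

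\begin{cor}\label{cor:framed}
The $\infty$-category of flow categories of framed derived orbifolds with isotropy in $\cF$ is equivalent to that of modules over the monoid ring $\bS[\cM_\cF]$.
\end{cor}

\begin{rem}
The closest earlier work on the coefficients is that of Pardon \cite{P2}, who identifies orbifold bordism groups with homology groups defined by global Thom spectra. This is an isomorphism of homology theories, and so does not determine a category of modules. An $E_\infty$ refinement of the derived orbifold bordism ring is anticipated by Abouzaid and Bai \cite{ABai}.
\end{rem}

\subsection{Novikov coefficients}

Let $\Pi$ be an abelian group with a nonzero homomorphism $\lambda\mapsto e(\lambda)$ to $\bR$, and let $\Gamma\subset\Pi$ be the monoid of elements of non-negative energy. The basic example is $\Gamma=[0,\infty)$. Write $\Flow_\Gamma$ for the corresponding category of \cite{AB}, and $\Flow^+_\Gamma$ for its filtered version, in which bimodules and higher simplices also have non-negative energy. Choose $\gamma\in\Gamma$ with $e(\gamma)>0$, and let $t=T^\gamma$ be the corresponding element of the monoid ring $R[\Gamma]$.

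\begin{thm}\label{thm:novikov}
The category $\Flow^+_\Gamma$ is equivalent to the category of $t$-complete $R[\Gamma]$-modules, with $*$ corresponding to $R[\Gamma]^\wedge_t$. The category $\Flow_\Gamma$ has the same objects, and its mapping spectra are obtained by inverting $t$.
\end{thm}

Thus the endomorphism ring of $*$ in $\Flow_\Gamma$ is the Novikov ring $R[\Gamma]^\wedge_t[t^{-1}]$. Taking $\cS=U$, all finite groups, and $\Gamma=[0,\infty)$, we obtain a description of the category in which \cite[Proposition 1.11]{AB} places the Hamiltonian Floer theory of an arbitrary closed symplectic manifold.

\subsection{How is the proof organised?}

Section \ref{sec:prelim} lists the results that we quote, and Section \ref{sec:global} defines $R$. In Section \ref{sec:bord} we build a symmetric monoidal $\infty$-category whose objects are finite groupoids and whose morphisms are families of derived orbifolds. Allowing groupoids as objects makes derived bordism a global ring spectrum whose transfers and products are tautological. In Section \ref{sec:PT} we identify this global ring, following the fixed point method of Conner and Floyd \cite{CF} and tom Dieck \cite{tD}. Section \ref{sec:comparison} turns families of derived orbifolds into flow simplices, and so identifies $\End(*)$. Section \ref{sec:generation} shows that the unit generates, and completes the proofs. The generation result of \cite[\S 8.1]{AB} requires a connectivity hypothesis which fails here, so we use a different argument.

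\subsection{What is left open?}

We do not treat energy monoids other than the trivial one and those of Theorem \ref{thm:novikov}. We do not compare the monoidal structure coming from Theorem \ref{thm:main} with a geometric product of flow categories, and we do not give generators and relations for $\pi_*R^U_\cF$.

\section{Orbifolds, bordism, and flow categories}\label{sec:prelim}

\subsection{Orbifolds and orbispaces}

An \emph{orbifold} is a second countable, separated, smooth Deligne--Mumford stack; it need not be effective. A map is \emph{representable} if it is injective on isotropy groups. An orbifold has \emph{finite type} if it is the interior of a compact orbifold with corners.

An \emph{orbispace} is a presheaf of spaces on $\cO$, and it is \emph{finite} if it is built from the $BG$ by finite colimits. We write $\pt$ for $BG$ when $G$ is trivial. We write $E\cF$ for the presheaf which is a point on $\cO_\cF$ and empty elsewhere, so that an orbifold maps to $E\cF$, uniquely, exactly when its isotropy lies in $\cF$. Finally, $B^{<}G\subset BG$ is the subpresheaf of non-invertible functors.

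Let $\bA^k$ be the affine span of the simplex $\Delta^k$. For a presheaf $D$ of spaces or categories on smooth manifolds, let $|D|$ be the realisation of $[k]\mapsto D(\bA^k)$, categories being replaced by their classifying spaces. This construction preserves finite products. We use the following facts.

\begin{itemize}
\item[(O1)] If $D$ is a stack of groupoids, then $[M,|D|]$ is the set of concordance classes of objects of $D(M)$, for every manifold $M$. This is \cite[Theorem 1.1]{BBP}, which extends a theorem of Madsen and Weiss \cite{MW}.
\item[(O2)] Orbifolds of finite type, with mapping spaces $|M\mapsto\operatorname{Hom}^{\mathrm{rep}}(M\times Y,Y')|$, form an $\infty$-category equivalent to that of finite orbispaces. Up to triangulation and smooth approximation, this is the theorem of Gepner and Henriques \cite{GH} together with Pardon's theorem that every finite orbi-CW complex is equivalent to a compact orbifold with boundary; see \cite[\S 1]{P2}.
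\item[(O3)] Every orbifold of finite type carries a complex vector bundle whose fibres are nonzero multiples of the regular representations of the isotropy groups \cite{P1}.
\end{itemize}

\subsection{Derived bordism groups}

A \emph{structure bundle} is a complex vector bundle if $\cS=U$, and the zero bundle if $\cS=\fr$. A \emph{cycle of degree $k$} is an orbifold $X$, called the \emph{thickening}, with a real vector bundle $E$, a continuous section $s$ with compact zero locus, and an isomorphism
\begin{equation}\label{eq:structure}
TX\oplus I^-\oplus W\cong E\oplus\bR^k\oplus I^+\oplus W
\end{equation}
over $s^{-1}(0)$. Here $I^\pm$ are structure bundles and $W$ is a real bundle. For $k<0$ we put $\bR^{-k}$ on the left.

A \emph{stabilisation} replaces $X$ by the total space of a real bundle $N$, adds $N$ to $E$ and the tautological section to $s$, adds one structure bundle to both of $I^\pm$, and enlarges $W$. The isomorphism \eqref{eq:structure} is extended by the identity on the new summands. These are the structured strong equivalences of \cite[\S 2]{AB}.

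For a map of orbispaces $Z'\to Z$, let $\Omega_k(Z,Z')$ be the group of cycles with boundary mapping to $(Z,Z')$, modulo stabilisation and bordism. These groups form a homology theory on orbispaces \cite[\S 1.2]{P2}: they have the long exact sequence of a pair, satisfy excision, and take disjoint unions to sums.

We freely make the following modifications of cycles and bordisms. Restriction to an open neighbourhood of the zero locus does not change the class, so we may assume that $X$ has finite type. We may smooth the bundles, and make $X$ effective by stabilising with a bundle from (O3). We may also assume $W=0$: stabilise by $N=W$, and conjugate \eqref{eq:structure} by the rotation exchanging $N$ and $W$.

A cycle over $BG$ is a derived $G$-manifold, and it maps to $B^<G$ when its thickening has no $G$-fixed point. Let $\cN^G_k$ be the bordism group of closed manifolds $C$, with trivial $G$-action, equipped with a virtual $G$-equivariant structure bundle $I$ and a stable isomorphism $TC\cong\bR^k\oplus I^G$.

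\begin{lem}\label{lem:fixed}
There is an isomorphism $\Omega_k(BG,B^<G)\cong\cN^G_k$ which takes a derived $G$-manifold $(X,E,s)$ to the zero locus of a transverse perturbation of the section $s|_{X^G}$ of $E^G$, with $I=I^+-I^-$.
\end{lem}

\begin{proof}
Perturb $s$ so that $s|_{X^G}$ is transverse, with zero locus $C$. After deleting from $X$ the complement in $X^G$ of a tubular neighbourhood of $C$, we may assume that $X^G$ is a stabilisation of $C$. Let $N^+$ be the normal bundle of $X^G$ and $N^-$ the complement of $E^G$ in $E$, both restricted to $C$. The complement of a small disc bundle around $X^G$ has no fixed points, so it can be discarded. On the disc bundle, deform $s$ linearly to the pullback of $s|_{X^G}$. This shows that the cycle is equivalent to the disc bundle $D(N^+)$, with obstruction bundle $N^-$ and the zero section. Stabilising and repeating the argument shows that we may add to both of $N^\pm$ any $G$-bundle without fixed vectors.

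The isomorphism \eqref{eq:structure} splits into its fixed part, which is the structure on $C$, and a stable isomorphism between $N^+-N^-$ and the moving part of $I$. Given $I$, a pair $N^\pm$ with such an isomorphism exists, and is unique up to stabilisation and homotopy. The same holds over bordisms. We thus get a homomorphism $\cN^G_k\to\Omega_k(BG,B^<G)$ which is right inverse to the map in the statement, and the first paragraph shows that it is onto.
\end{proof}

\begin{cor}\label{cor:connective}
If $\cS=\fr$, then $\Omega_k(Z,Z')=0$ for $k<0$.
\end{cor}

\begin{proof}
Since $\Omega_*$ is a homology theory, it suffices to treat $\Omega_k(BG)$. The orbispace $B^<G$ is built from cells with smaller isotropy, and $\cN^G_k$ is framed bordism. The result follows by induction on $|G|$.
\end{proof}

\subsection{Flow categories}

A flow $n$-simplex \cite[\S 4]{AB} has object sets $P_0,\dots,P_n$, whose elements carry virtual vector spaces. For $p\in P_i$ and $r\in P_k$ with $i\le k$, it has effective derived orbifolds with corners $\bX^\lambda(p,r)$, which we call its \emph{entries}. The facets of an entry are of two kinds: stabilisations of products $\bX^{\mu}(p,q)\times\bX^{\lambda-\mu}(q,r)$, and one facet for each omitted vertex $i<j<k$. The tangential structure is as in \eqref{eq:structure}, relative to the virtual vector spaces, with $\bR^{\{r\}}$ added on the left and $\bR^{\{i+1,\dots,k\}}$ on the right. Each face of $\Delta^n$ carries data of the same kind, mapping by stabilisations onto the corresponding strata. For fixed $p$, the union of the zero loci below any given energy is compact.

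When $\Gamma$ is trivial we set $\Flow^+_\Gamma=\Flow_0$. We take the following from \cite{AB}, along with its conventions on size.

\begin{itemize}
\item[(F1)] Flow simplices form the underlying semisimplicial set of a stable quasicategory, whose identity morphisms are the diagonal bimodules and whose zero morphisms are the empty bimodules \cite[Theorem 1.6, \S\S 5--7]{AB}. The constructions there preserve non-negativity of energies, so they apply to $\Flow^+_\Gamma$ as well as to $\Flow_\Gamma$; see \cite[Remark 4.3, Appendix B]{AB}.
\item[(F2)] The homotopy groups of the mapping spectra are bordism groups of flow bimodules, under disjoint union. In particular $\pi_*\Flow_0(*,*)$ is the ring $\Omega_*(E\cF)$ \cite[\S 1.2]{AB}.
\item[(F3)] Suspension adds $\bR$ to the virtual vector spaces. The cofibre of a bimodule $\bX\to\bY$ of non-negative energy is the flow category with the objects of $\Sigma\bX$ and of $\bY$, in which the bimodule supplies the morphisms from the former to the latter \cite[\S\S 7.4--7.5]{AB}.
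\end{itemize}

By (F2), disjoint unions of flow categories are coproducts in $\Flow^+_\Gamma$, which is therefore cocomplete. The object $*$ is compact in $\Flow_0$ \cite[Lemma 8.1]{AB}.

\section{The coefficient ring}\label{sec:global}

This section makes the definition \eqref{eq:R} precise. It involves no derived orbifolds.

\subsection{Global spectra}

Let $\Span$ be the $\infty$-category of finite groupoids in which a morphism from $A$ to $A'$ is a span $A\leftarrow K\to A'$. Let $\Span^r$ be the subcategory of spans with faithful left leg. Both are semiadditive under disjoint union and symmetric monoidal under cartesian product. A subscript $\cF$ restricts all isotropy groups to $\cF$.

A \emph{global spectrum} is a functor $(\Span^r)^{\op}\to\Sp$ preserving finite sums; by a theorem of Lenz \cite{Lenz}, this agrees with Schwede's notion \cite{Schwede} for finite groups. Global spectra form a symmetric monoidal $\infty$-category $\Sp^{\gl}$ under Day convolution, with unit $\mathbf S$. A \emph{global space} is a presheaf on connected finite groupoids and all functors. There is a symmetric monoidal left adjoint $\Sigma^\infty_+$ from global spaces to $\Sp^\gl$. The objects $\Sigma^\infty_+A'$, for finite groupoids $A'$, generate $\Sp^\gl$, and the value of $\Sigma^\infty_+A'$ at $A$ is the group completion of $\Span^r(A,A')$. We refer to \cite{GGN} for the multiplicative properties of group completion.

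For an orbispace $Z$, let $\mathbf E[Z]$ be the colimit of $\mathbf E(BH)$ along transfers, taken over all maps $BH\to Z$.

\begin{lem}\label{lem:generators}
The spectrum $(\Sigma^\infty_+A')[Z]$ is the group completion of the monoid of finite groupoids $K$ with a functor $K\to A'$ and a map of orbispaces $K\to Z$.
\end{lem}

\begin{proof}
This commutative monoid is free on the space
\[
\coprod_{H}\bigl(\Fun(BH,A')\times Z(BH)\bigr)_{h\Aut(BH)},
\]
so its group completion preserves colimits in $Z$. For $Z=BG$ the assertion is the definition.
\end{proof}

Restrict $\mathbf E$ to $\Span^r_\cF$, take the left Kan extension to $\Span_\cF$, and evaluate at $\pt$. This functor is lax symmetric monoidal and preserves colimits. It receives a natural map from $\mathbf E[E\cF]$, given by transfer along $BG\to\pt$. By Lemma \ref{lem:generators}, this map is an equivalence on the generators with isotropy in $\cF$, and hence always. This defines the $E_\infty$ ring structures in \eqref{eq:R}. For the unit we get the group completion of the semiring $\Span_\cF(\pt,\pt)$, which is free on the monoid $\cM_\cF$. Therefore
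\begin{equation}\label{eq:Rfr}
R^{\fr}_\cF\simeq\bS[\cM_\cF].
\end{equation}

We recall geometric fixed points in this language.

\begin{lem}\label{lem:Phi}
There are jointly conservative, symmetric monoidal, colimit preserving functors $\Phi^G\colon\Sp^\gl\to\Sp$, with $\Phi^G\Sigma^\infty_+F=\Sigma^\infty_+F(BG)$ for a global space $F$, and natural cofibre sequences
\begin{equation}\label{eq:separation}
\mathbf E[B^<G]\to\mathbf E(BG)\to\Phi^G\mathbf E .
\end{equation}
If $\mathbf E$ is a commutative ring, these are maps of $\mathbf E(BG)$-modules, and the second is a ring map.
\end{lem}

\begin{proof}
The functor $\Fun(BG,-)$ preserves finite limits, finite sums, and faithful functors. It thus induces a symmetric monoidal colimit preserving endofunctor of $\Sp^\gl$. Let $\Phi^G$ be its composite with evaluation at $\pt$. Evaluation at $\pt$ is symmetric monoidal, because $\Span^r(\pt,A')$ is the free commutative monoid on the space $A'$. The second map in \eqref{eq:separation} comes from the object $\id$ of $\Fun(BG,BG)$.

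On a generator, this map takes a finite $G$-set, with a functor from its action groupoid to $A'$, to its set of fixed points. The monoid of such $G$-sets is the product of the submonoid with trivial action and the submonoid without fixed points. By Lemma \ref{lem:generators}, the latter gives the first term of \eqref{eq:separation}. The pairings $\mathbf E(BG)\otimes\mathbf E'[Z]\to(\mathbf E\otimes\mathbf E')[Z]$, for $Z$ over $BG$, are induced on generators by the product of $G$-sets, which commutes with taking fixed points. This gives the last assertion. Conservativity follows from \eqref{eq:separation} by induction on $|G|$.
\end{proof}

\subsection{Inverting Thom classes}

For a manifold $M$, let $V(M,BG)$ be the following groupoid. An object is a complex representation $E$ of $G$ with a continuous map $s\colon M\to E^G$. A morphism is a smooth $M$-family of isomorphisms preserving $s$. Direct sum makes $V$ a commutative monoid. The pairs for which $s$ is nowhere zero form a union of components $V^\circ$, which is an ideal. Hence
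\[
\Thom=|V/V^\circ|
\]
is a commutative monoid in pointed global spaces. It is the wedge of the Thom spaces of the universal complex vector bundles. Its value at $BG$ is the Thom space of the bundle $E^G$ over $\coprod_E B\Aut_G(E)$.

The fibre inclusions $S^{E^G}\to\Thom(BG)$ define the \emph{Thom classes} $\tau_E$ in the homotopy of $\Phi^G\Sigma^\infty\Thom$. They satisfy $\tau_{E\oplus E'}=\tau_E\tau_{E'}$.

\begin{defin}\label{def:MUP}
The global ring $\MUP$ is the commutative $\Sigma^\infty\Thom$-algebra such that, for each $G$, the map $\Phi^G\Sigma^\infty\Thom\to\Phi^G\MUP$ is the localisation at the Thom classes.
\end{defin}

If $\mathbf E$ and $\mathbf E'$ both have this property, then their maps to $\mathbf E\otimes_{\Sigma^\infty\Thom}\mathbf E'$ are equivalences by Lemma \ref{lem:Phi}. So the algebra is unique up to equivalence.

\begin{rem}
The underlying $G$-spectrum is the telescope of multiplication by the Thom class of the regular representation, as one checks on geometric fixed points. This is the periodic form of tom Dieck's spectrum \cite{tD}; see \cite[\S 6.1]{Schwede} for the point-set theory. We do not use these descriptions, and the existence of $\MUP$ is part of Theorem \ref{thm:PT}.
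\end{rem}

\section{Families of derived orbifolds}\label{sec:bord}

Here we construct a spectrum representing derived orbifold bordism, in a way that makes products and transfers evident. To control stabilisations, we require obstruction bundles to be pulled back from an auxiliary orbifold.

\subsection{Targets and charts}

\begin{defin}
A \emph{target} $\sY=(Y,\xi,\eta)$ is an orbifold $Y$ of finite type, with a smooth real vector bundle $\xi$ and a smooth structure bundle $\eta$. An \emph{$M$-family of morphisms} $\sY\to\sY'$ is a smooth representable map $f\colon M\times Y\to Y'$, with smooth splittings
\[
f^*\xi'\cong\xi\oplus N,\qquad f^*\eta'\cong\eta\oplus J ,
\]
the second being a splitting of structure bundles.
\end{defin}

In a composite the complements are added. Realising the presheaves of morphisms gives an $\infty$-category $\cT$ of targets, which by (O2) has a functor to finite orbispaces.

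\begin{lem}\label{lem:filtered}
For each orbispace $Z$, the $\infty$-category $\cT_{/Z}$ of targets with a map $Y\to Z$ is filtered.
\end{lem}

\begin{proof}
Consider a finite diagram $(Y_i,\xi_i,\eta_i)$. By (O2), the colimit of the $Y_i$ is an orbifold $Y$ of finite type over $Z$. Take a bundle $\zeta$ on $Y$ as in (O3), and consider the target $(Y,\zeta^{\oplus n},\zeta^{\oplus n})$, with last entry zero in the framed case. The space of lifts of the colimit cocone to a cocone with this vertex is a finite limit of spaces of split injections of $\xi_i$ and $\eta_i$ into the pullback of $\zeta^{\oplus n}$. Over a cell $D^d\times BG$ of $Y_i$, such injections are, up to homotopy, maps to a product of Stiefel manifolds whose connectivity tends to infinity with $n$. So the limit is nonempty for large $n$.
\end{proof}

\begin{defin}
A \emph{chart} over $M$ with target $\sY$ consists of
\begin{enumerate}
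\item an orbifold $X$ and a smooth representable map $(\pi,u)\colon X\to M\times Y$, where $\pi$ is a submersion, with vertical tangent bundle $T_\pi$;
\item a continuous section $s$ of $u^*\xi$, whose zero locus is proper over $M$;
\item a structure bundle $I^+$ on $X$, and an isomorphism $\phi\colon T_\pi\oplus u^*\eta\cong u^*\xi\oplus I^+$ over the zero locus.
\end{enumerate}
\end{defin}

Charts and their isomorphisms form a stack of groupoids $D_\sY$, which is symmetric monoidal under disjoint union. An $M$-family of morphisms \emph{pushes forward} a chart: we stabilise it by the pullbacks of $N$ and $J$, and map the new thickening to $Y'$ through $f\circ(\pi,u)$. This makes $\sY\mapsto|D_\sY|$ a functor from $\cT$ to commutative monoids. Define
\begin{equation}\label{eq:h}
h(Z)=\colim_{\sY\in\cT_{/Z}}|D_\sY| .
\end{equation}

If $X'\subset X$ is an open set containing the zero locus, then deleting $(X\setminus X')\times[1,\infty)$ from $X\times\bR$ gives a concordance from $X$ to $X'$. Taking $X'=\emptyset$, we see that the substack of charts with empty zero locus has contractible realisation.

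\subsection{Homotopy groups}

A chart over $\bR^k$ with compact zero locus is also a chart over $S^k$ whose fibre at infinity is empty. It thus defines an element of $\pi_k|D_\sY|$. Its total space is a cycle of degree $k$.

\begin{prop}\label{prop:groups}
There are natural isomorphisms $\Omega_k(Z)\cong\pi_kh(Z)$ for $k\ge0$, under which a chart over $\bR^k$ with compact zero locus corresponds to its total space. They extend to isomorphisms of relative groups for $k\ge1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:filtered}, $\pi_kh(Z)$ is the colimit of the $\pi_k|D_\sY|$. By (O1), a class is represented by a chart over $S^k$, unique up to concordance, whose fibre at infinity is concordant to the empty chart. Taking total spaces, with the bounding stable framing of $S^k$, gives a homomorphism to $\Omega_k(Z)$. We can make the chart constant near infinity, and insert the concordance to the empty chart there. Since $|D_\sY|$ is an $H$-space, based classes are determined by free ones. Hence every class comes from a chart over $\bR^k$ with compact zero locus.

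Conversely, let $(X,E,s)$ be a cycle of degree $k$, of finite type and with $W=0$. For a smooth map $g\colon X\to\bR^k$, its \emph{graph chart} has target $(X,E\oplus\bR^k,I^-)$, thickening $X\times\bR^k\to\bR^k$, and section
\[
(x,b)\mapsto(s(x),\,g(x)-b).
\]
Its class does not depend on $g$, and its total space represents the class of $X$. The class is unchanged by shrinking $X$. It is unchanged by stabilisation, because the graph charts of $X$ and of its stabilisation have the same pushforward to the target $(X,E\oplus N\oplus\bR^k,I^-\oplus J)$.

Given a bordism, attach infinite collars to its two ends. Let the first coordinate of $g$ be a function which is a collar coordinate near the ends and takes the values $0$ and $1$ on the two boundary components, with the bordism as the preimage of $[0,1]$. Let the other coordinates vanish. The graph chart over $\bR\times\bR^k$ is then a concordance. After shrinking, its ends are pushforwards of the graph charts of the boundary components. So graph charts define a map $\Omega_k(Z)\to\pi_kh(Z)$.

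To see that this map is onto, take a chart $\pi\colon X\to\bR^k$ of finite type, with compact zero locus and target $(Y,\xi,\eta)$. Consider $X\times\bR^k$, with target $(Y,\xi\oplus\bR^k,\eta)$, section $(s(x),v)$, and projection
\[
(x,v)\mapsto\pi(x)-av,\qquad a\in\bR .
\]
These are submersions with vertical tangent bundle $T_\pi\oplus\bR^k$, and the zero locus does not depend on $a$. For $a=0$ we have a pushforward of the given chart. For $a=1$ we have a pushforward of the graph chart of its total space, with $g=\pi$. This proves the absolute case.

Given a cycle with boundary over $(Z,Z')$, attach an infinite collar, and let the first coordinate of $g$ be a collar coordinate extended to a negative function on the interior. The graph chart has compact zero locus over the half-space $b_1\le0$. Over $b_1=0$ it is, after shrinking, a pushforward of the graph chart of the boundary. This defines a relative homotopy class, and the same construction on bordisms shows that it depends only on the bordism class. We obtain a map of long exact sequences, and conclude by the five lemma.
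\end{proof}

In particular $h(Z)$ is grouplike, and we regard it as a connective spectrum. Products of targets and of charts give natural pairings $h(\pt)\otimes h(Z)\to h(Z)$. Fibre products over $BG$ give pairings $h(BG)\otimes h(Z)\to h(Z)$ for $Z$ over $BG$. By Proposition \ref{prop:groups}, these induce the corresponding products of cycles.

If $\cS=U$, let $\beta\in\Omega_2(\pt)$ be the class of a point with $I^-=\bC$ and $I^+=0$. It is invertible in $\Omega_*(\pt)$, its inverse being a point with $I^+=\bC$. If $\cS=\fr$, let $\beta=1$. Set $H(Z)=h(Z)[\beta^{-1}]$.

\begin{cor}\label{cor:colimits}
The cofibre of $H(Z')\to H(Z)$ has homotopy groups $\Omega_*(Z,Z')$ in all degrees. The functor $H$ preserves colimits.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:groups}, by periodicity if $\cS=U$ and by Corollary \ref{cor:connective} if $\cS=\fr$. By excision, $H$ preserves pushouts, and $H(\emptyset)=0$. It preserves filtered colimits because the orbispaces underlying targets are compact.
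\end{proof}

\subsection{A symmetric monoidal category of charts}\label{sec:Bord}

For finite groupoids $A$ and $A'$, let $\cK_M(A,A')$ be the following $(2,1)$-category. An object is a target, with a map $Y\to A\times A'$, together with a chart over $M$. A morphism is an $M$-family of morphisms of targets over $A\times A'$, together with an isomorphism from the pushforward of the first chart to the second.

Let $\cK(A,A')$ be the Grothendieck construction of $M\mapsto\cK_M(A,A')$ over the category of Euclidean spaces $\bR^m$ and affine maps. Thus a morphism $(M,X)\to(M',X')$ is an affine map $g\colon M\to M'$ with a morphism $X\to g^*X'$. The simplicial set of affine maps from $\bA^\bullet$ to $\bR^m$ is contractible. By cofinality, the classifying space of $\cK(A,A')$ is therefore $|M\mapsto\cK_M(A,A')|$.

The composite of objects of $\cK(A,A')$ and $\cK(A',A'')$ has target $Y\times_{A'}Y'$ and thickening $X\times_{A'}X'$ over $M\times M'$; the bundles, sections, and structures are added. These fibre products are finite covers of the ordinary products, so no transversality is needed. The tensor product is defined in the same way by cartesian products. Both operations are given by finite limits of stacks and direct sums of bundles, so they are coherent exactly as for ordinary spans. Replacing each $\cK(A,A')$ by its classifying space, we get a symmetric monoidal $\infty$-category $\Bord$.

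We need two variants. In $\Bord^r$ the map $Y\to A$ is required to be representable. In $\Bord_\cF$ all isotropy groups lie in $\cF$. Taking $M$ to be a point, $X=Y$ a finite groupoid, and all bundles zero, gives compatible symmetric monoidal functors
\begin{equation}\label{eq:spanbord}
\Span^r\to\Bord^r,\qquad \Span_\cF\to\Bord_\cF .
\end{equation}
The categories $\cK_M$ take disjoint unions in either variable to products. Hence $\Bord^r$ and $\Bord_\cF$ are semiadditive, and these functors preserve sums.

\begin{lem}\label{lem:homs}
We have $\Bord^r(A,\pt)\simeq h(A)$ and $\Bord_\cF(\pt,\pt)\simeq h(E\cF)$. Transfers correspond to the functoriality of $h$.
\end{lem}

\begin{proof}
For fixed $M$, the classifying space of $\cK_M$ is the bar construction for the colimit of $D_\sY(M)$ over the category of targets and $M$-families of morphisms. Put $M=\bA^\bullet$ and realise in this direction first. As realisation preserves finite products, we obtain the bar construction for \eqref{eq:h}. Realisation commutes with passing to morphisms over $A$, because the groupoid of maps $\bA^k\times Y\to A$ does not depend on $k$. A transfer acts by composing the map $Y\to A$ with a functor.
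\end{proof}

Thus $\Bord^r$ and $\Bord_\cF$ are additive, and $h(E\cF)$ is an $E_\infty$ ring.

\section{The Pontryagin--Thom equivalence}\label{sec:PT}

The functor represented by the unit of $\Bord^r$ is lax symmetric monoidal. Its restriction to $\Span^r$ is therefore a commutative global ring spectrum $\mathbf h$, with $\mathbf h(A)=h(A)$. Set $\mathbf H=\mathbf h[\beta^{-1}]$. By Corollary \ref{cor:colimits}, the assembly map
\begin{equation}\label{eq:assembly}
\mathbf H[Z]\to H(Z)
\end{equation}
is an equivalence for every orbispace $Z$. Combining this with Lemmas \ref{lem:fixed} and \ref{lem:Phi}, we get isomorphisms of $\Omega_*(BG)$-modules
\begin{equation}\label{eq:PhiH}
\pi_*\Phi^G\mathbf H\cong\Omega_*(BG,B^<G)\cong\cN^G_* .
\end{equation}

\begin{thm}\label{thm:PT}
The commutative global ring spectrum $\mathbf H$ is equivalent to $\mathbf S$ if $\cS=\fr$, and to $\MUP$ if $\cS=U$.
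\end{thm}

\begin{proof}
Suppose first that $\cS=\fr$. By \eqref{eq:PhiH}, the ring map $h(\pt)\to\Phi^G\mathbf H$ is an equivalence for each $G$. So it suffices to show that the unit $\bS\to h(\pt)$ is an equivalence. For a space $Z$ we have $h(Z)\simeq h(\pt)\otimes\Sigma^\infty_+Z$, and the unit induces the map $Z\to\Omega^\infty h(Z)$ which takes $z$ to a point lying over $z$. By Proposition \ref{prop:groups}, it takes $f\colon S^{n+k}\to S^n$ to the bordism class of $(S^{n+k},f)$. Under the suspension isomorphism this is the class of a regular fibre of $f$. The classical Pontryagin--Thom theorem finishes this case.

Now let $\cS=U$. We first construct a ring map. To an object $(E,s)$ of $V(M,BG)$ associate the target $(BG,E,E)$ and the chart $M\times BG$, with section $s$, $I^+=0$, and $\phi=\id_E$. This is natural in $M$ and $BG$, and takes direct sums to fibre products over $M\times BG$. It takes $V^\circ$ to charts with empty zero locus. These form an ideal and a union of components in the categories $\cK_M$, and their realisation is contractible. Collapsing them and realising, we obtain a map of commutative monoids $\Thom\to\Omega^\infty\mathbf h$ which takes the base point to zero. Its adjoint gives a map of commutative rings
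\[
\theta\colon\Sigma^\infty\Thom\to\mathbf H .
\]

Next we compute $\theta$ on a class in $\pi_m\Thom(BG)$. Represent the class by an open set $U\subset\bR^m$ of finite type, a complex $G$-bundle $E$ on $U$, and a transverse section $s$ of $E^G$ with compact zero locus $C$. Consider the chart $U\times BG\to\bR^m$ with target $(U\times BG,E,E)$ and section $s$. A smooth simplex in $U$ and a trivialisation of $E$ over it give an object of $V$. They also give a morphism from the chart associated to this object to the pullback of $U\times BG$, with $N=J=0$. These morphisms are natural, so they form a homotopy. Hence $\theta$ takes our class to that of the chart $U\times BG$. Under \eqref{eq:PhiH}, its image in $\cN^G_m$ is $C$, with $I=-E$.

Let $\rho$ be the complex regular representation. The last computation shows that $\tau_\rho$ acts on $\cN^G_*$ by replacing $I$ with $I-\rho$ and raising the degree by $2$. This is invertible. Every $\tau_E$ divides a power of $\tau_\rho$, so $\Phi^G\theta$ inverts all Thom classes.

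The localisation of $\Sigma^\infty\Thom(BG)$ at $\tau_\rho$ is the spectrum whose even spaces are all $\Thom(BG)$, with structure maps given by $\tau_\rho$. So we must show that
\[
\colim_n\pi_{k+2n}\Thom(BG)\to\cN^G_k,\qquad (C,E)\mapsto(C,\,n\rho-E),
\]
is bijective. By the classical Pontryagin--Thom theorem, the $n$th term is the bordism group of closed submanifolds $C\subset\bR^{k+2n}$, with a complex $G$-bundle $E$ and an isomorphism of $E^G$ with the normal bundle. Every virtual complex $G$-bundle on a compact manifold has the form $n\rho-E$ for large $n$. For larger $n$, the manifold embeds in $\bR^{k+2n}$ and the stable isomorphisms are realised by actual ones. The same holds for bordisms, relative to their boundaries. The map is thus bijective, and $\mathbf H$ satisfies Definition \ref{def:MUP}.
\end{proof}

\begin{cor}\label{cor:ring}
There is an equivalence of $E_\infty$ rings $R\simeq H(E\cF)$.
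\end{cor}

\begin{proof}
The functors \eqref{eq:spanbord} give a ring map from the restriction of $\mathbf h$ to $\Span^r_\cF$ to the restriction of $\Bord_\cF(-,\pt)$. By adjunction and evaluation at $\pt$, we get a ring map $\mathbf h[E\cF]\to h(E\cF)$. By Lemma \ref{lem:homs} it is the assembly map. After inverting $\beta$ it is the equivalence \eqref{eq:assembly}, and its source is $R$ by Theorem \ref{thm:PT}.
\end{proof}

\section{From charts to flow simplices}\label{sec:comparison}

Let $\Bord^0_\cF\subset\Bord_\cF$ be the full subcategory of finite sets. Our goal in this section is the following comparison.

\begin{prop}\label{prop:comparison}
There is an additive functor $\Bord^0_\cF\to\Flow_0$, taking $\pt$ to $*$, which induces an equivalence of associative ring spectra $H(E\cF)\simeq\Flow_0(*,*)$.
\end{prop}

\subsection{Preliminary reductions}

Charts with effective thickening are preserved by pullback, pushforward, and composition over finite sets. If $\zeta$ is as in (O3), pushing forward along $(Y,\xi,\eta)\to(Y,\xi\oplus\zeta,\eta)$ makes every chart effective. By Lemma \ref{lem:filtered}, restricting to effective charts thus does not change $\Bord^0_\cF$.

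Let $\bB$ be the bicategory of finite sets whose category of morphisms from $P$ to $P'$ is the homotopy category of the effective part of $\cK(P,P')$. Its Duskin nerve $N\bB$ presents the $\infty$-category obtained by inverting all $2$-cells. Indeed, after strictifying $\bB$, the counit from the simplicial category generated by $N\bB$ is a weak equivalence on mapping spaces, by \cite[Theorem 4.2.7]{LurieG}. It therefore suffices to construct a functor on $N\bB$.

We use a theorem of Tanaka \cite{Tanaka} to ignore degeneracies. If one forgets the degeneracies of a quasicategory $K$ and freely adjoins new ones, the counit to $K$ is the localisation at the old degenerate edges. By induction on skeleta, the same holds for any simplicial set. Consequently:
\begin{equation}\label{eq:tanaka}
\parbox{28em}{a semisimplicial map from a simplicial set to a quasicategory which takes degenerate edges to equivalences determines a functor.}
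\end{equation}

\subsection{The construction}

An $n$-simplex of $N\bB$ consists of finite sets $P_0,\dots,P_n$, charts $X_{ik}$ over Euclidean spaces $M_{ik}$ for $i<k$, and associative morphisms
\begin{equation}\label{eq:lax}
X_{ij}\times_{P_j}X_{jk}\to X_{ik},
\end{equation}
covering affine maps $m_{ijk}\colon M_{ij}\times M_{jk}\to M_{ik}$. Define
\[
c_{ik}\colon[0,1]^{\{i+1,\dots,k-1\}}\to M_{ik}
\]
to be the unique map which is affine in each coordinate $x_j$ separately, and has the following values on vertices. The vertex whose vanishing coordinates are $j_1<\dots<j_l$ goes to the image of the origin under
\[
M_{ij_1}\times M_{j_1j_2}\times\dots\times M_{j_lk}\to M_{ik}.
\]
On the face $x_j=0$ we have $c_{ik}=m_{ijk}\circ(c_{ij}\times c_{jk})$. On the face $x_j=1$ we get the map defined by the simplex with the vertex $j$ omitted. In each case the two sides are affine in each coordinate and agree on vertices.

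Give all objects the zero virtual vector space. For $p\in P_i$ and $r\in P_k$, let $\bX(p,r)$ be empty if $i=k$, and let it be the part of $c_{ik}^*X_{ik}$ over $(p,r)$ if $i<k$. Since $\pi$ is a submersion and the zero locus is proper, this is an effective derived orbifold with corners with compact zero locus. By \eqref{eq:lax}, its face $x_j=0$ is a stabilisation of
\[
\coprod_{q\in P_j}\bX(p,q)\times\bX(q,r).
\]
These stabilisations are associative: all the bundles involved are pulled back from targets, so composites are given by direct sums. The face $x_j=1$ is the facet at which $j$ is omitted. To each face of $\Delta^n$ we assign the same construction for the corresponding face of the simplex of $N\bB$.

For the tangential structure, choose a splitting
\[
T\bigl(c_{ik}^*X_{ik}\bigr)\cong T_\pi\oplus\bR^{\{i+1,\dots,k-1\}},
\]
and use it to frame the normal directions of the faces. Splittings form a convex set, and those prescribed on the faces by smaller simplices agree on intersections. So we can choose them compatibly by induction on $n$. Take the direct sum of $\phi$, the identity on the cube directions, and the identification $\bR^{\{r\}}\cong\bR^{\{k\}}$, following the convention of \cite[\S 8.2]{AB}. On the face $x_j=0$ the normal direction, labelled $\bR^{\{q\}}$, is sent to $\bR^{\{j\}}$, as the structure on $\bX(p,q)$ requires.

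We have defined a semisimplicial map $N\bB\to\Flow_0$. It takes the identity of $P$ to the diagonal bimodule of the flow category with objects $P$ and no morphisms. By \eqref{eq:tanaka}, it defines a functor $\Bord^0_\cF\to\Flow_0$. This functor takes disjoint unions and their inclusion maps to coproducts, so it is additive. It therefore induces a ring map
\begin{equation}\label{eq:ringmap}
h(E\cF)\to\Flow_0(*,*).
\end{equation}

\subsection{The effect on homotopy groups}

\begin{proof}[Proof of Proposition \ref{prop:comparison}]
Let $\sigma_k$ be the image in $\Flow_0$ of the degenerate $k$-simplex on $\pt$. Let $Q$ be the semisimplicial set whose $k$-simplices are the flow $(k+1)$-simplices with last vertex $*$ and opposite face $\sigma_k$. It is the pullback of the right fibration $(\Flow_0)_{/*}\to\Flow_0$ along a map from the terminal semisimplicial set which takes its edge to an equivalence. So $Q$ is a Kan model for the space of endomorphisms of $*$. A $k$-simplex of $Q$ whose faces are at the empty base point has, as its entry from $0$ to $k+1$, a cycle of degree $k$. Homotopies between such simplices are bordisms up to stabilisation. This is the isomorphism $\pi_kQ\cong\Omega_k(E\cF)$ of (F2).

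Our functor acts on mapping spaces through the map $N\bB(\pt,\pt)^{\op}\to Q$ obtained by placing identity $1$-cells on the first $k+1$ vertices. This map is independent of the auxiliary choices up to homotopy, even after pullback to another simplicial set $K$, since the choices can be extended from $K\times\partial\Delta^1$ to $K\times\Delta^1$.

By Proposition \ref{prop:groups}, a class in $\pi_kh(E\cF)$ is represented by an effective chart $X$ over $\bA^k$ whose thickening lies over the interior of $\Delta^k$. Let $\cC$ be the category of affine maps $g\colon\bR^m\to\bA^k$. Let $\cC_i$ be the subcategory of maps into the span of the $i$th facet of $\Delta^k$. Then $N\cC/\bigcup_iN\cC_i\simeq S^k$, and the functor $g\mapsto g^*X$ represents our class.

The flow simplex associated to a chain $g_0\leftarrow\dots\leftarrow g_l$ in $\cC$ depends only on the points $b_j=g_j(0)$. Explicitly, its entry from $0$ to $l+1$ is the pullback of $X$ along
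\begin{equation}\label{eq:cube}
(x_1,\dots,x_l)\mapsto\sum_{j=0}^{l}(1-x_j)\,x_{j+1}\cdots x_l\,b_j,\qquad\text{where }x_0=0 .
\end{equation}
So, for suitable choices, the map to $Q$ factors through the simplicial set of tuples of points of $\bA^k$. It takes tuples lying in the span of a facet to the base point. The map from $(N\cC,\bigcup_i N\cC_i)$ to this pair is an equivalence, because the total spaces are contractible and corresponding intersections of the subcomplexes are both contractible or both empty.

The relative fundamental class is represented by the tuple of vertices of $\Delta^k$. For this tuple, \eqref{eq:cube} maps the open cube diffeomorphically onto the open simplex, and maps the boundary to the boundary. Hence the image of our class in $\pi_kQ$ is, up to a sign depending only on $k$, the total space of $X$.

By Proposition \ref{prop:groups}, the map \eqref{eq:ringmap} is therefore an isomorphism on $\pi_k$ for $k\ge0$. By (F2), it takes $\beta$ to a unit, so it factors through $H(E\cF)$ \cite[\S 7.2.3]{HA}. The resulting map is an equivalence, by periodicity if $\cS=U$ and by Corollary \ref{cor:connective} if $\cS=\fr$.
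\end{proof}

\section{Generation and completion}\label{sec:generation}

It remains to pass from the unit to all flow categories. In this section $\Gamma$ is either trivial or as in Theorem \ref{thm:novikov}. The idea is to record energies in the set of objects, which reduces each construction to a sequence of extension problems in $\Flow_0$.

\subsection{Extending flow categories}

We use the following dictionary, which is (F3) applied twice. A $2$-simplex whose long edge is empty determines a flow category on $P_0\amalg P_1\amalg P_2$ with no morphisms from $P_j$ to $P_i$ for $i<j$, and conversely. One suspends the objects of $P_i$ a total of $2-i$ times, and absorbs the extra trivial summands into the bundles $W$.

\begin{lem}\label{lem:extension}
Suppose that we are given objects of $\Flow_0$ with object sets $P_0\amalg P_1$ and $P_1\amalg P_2$. Assume that they agree on $P_1$ and have no morphisms from $P_j$ to $P_i$ for $i<j$. Let $\bX_i$ be the flow category on $P_i$. If the spectrum $\Flow_0(\bX_0,\bX_2)$ is zero, then both extend to a flow category on $P_0\amalg P_1\amalg P_2$.
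\end{lem}

\begin{proof}
Up to suspension, the data are composable bimodules $\bX_0\to\bX_1\to\bX_2$. With the empty bimodule as long edge they form the boundary of a $2$-simplex. It commutes in the homotopy category by hypothesis, so it has a filler. Take the entries of the filler as the morphisms from $P_0$ to $P_2$. The given entries act on them through their maps to the strata of the filler.
\end{proof}

For an object $\bY$ of $\Flow^+_\Gamma$, consider the pairs $(y,\mu)$, with $y$ an object of $\bY$ and $\mu\in\Gamma$. Declare the morphisms from $(y,\mu)$ to $(y',\mu')$ to be $\bY^{\mu'-\mu}(y,y')$, which is empty if $\mu'-\mu\notin\Gamma$. We call this \emph{unrolling}. For $a>0$, the pairs with $e(\mu)<a$ form an object $\bY_{<a}$ of $\Flow_0$. If $\Gamma$ is trivial, then $\bY_{<a}=\bY$.

Call a flow category \emph{reduced} if each entry with empty zero locus has empty thickening.

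\begin{lem}\label{lem:reduced}
Every object of $\Flow^+_\Gamma$ is a retract of a reduced one.
\end{lem}

\begin{proof}
Call an entry of $\bY$ \emph{idle} if its zero locus is empty. In the degenerate $2$-simplex on $\bY$, delete from all entries each stratum which has an idle entry of the middle vertex as a factor. Any breaking of an idle entry has an idle factor. So the deleted sets are closed, are disjoint from the zero loci, and are compatible with the structure maps. The result is a $2$-simplex whose middle vertex is reduced and whose long edge is still the identity of $\bY$.
\end{proof}

\begin{prop}\label{prop:generation}
Let $\bY$ be an object of $\Flow^+_\Gamma$. If $\Gamma$ is trivial, assume that $\Flow_0(*,\bY)\simeq0$. Otherwise assume that $\Flow_0(*,\bY_{<a})\simeq0$ for all positive $a\in e(\Gamma)$. Then $\bY\simeq0$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:reduced}, it suffices to show that a morphism $\bX\to\bY$ is null whenever $\bX$ is reduced. Apply the dictionary to the composite of this morphism with $\id_\bX$. We then have all the entries of a flow category on two copies of the objects of $\bX$ and one copy of those of $\bY$, except for the entries $\bW^\mu(p,y)$ from the first copy of $\bX$ to $\bY$. We must construct these.

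Fix $p$ and an energy bound. As $\bX$ is reduced and proper, only finitely many entries $\bX^\lambda(p,q)$ below this bound are nonempty. A chain of $m$ nonempty entries starting at $p$ gives a zero in a corner of codimension $m-1$. By compactness, the chains below the bound therefore have bounded length. In particular $\bX^0(p,p)$ is empty.

Let $c=e(\gamma)$, or $c=1$ if $\Gamma$ is trivial. Define $a^0_p=0$ and
\[
a_p^{n+1}=\min\Bigl(\{(n+1)c\}\cup\{e(\lambda)+a^n_q:\bX^\lambda(p,q)\ne\emptyset\}\Bigr).
\]
By induction $a_p^n$ is non-decreasing in $n$. It is the sum of $(n-m)c$ and the energy of a chain of some length $m\le n$ starting at $p$. So it tends to infinity with $n$.

Suppose that $\bW^\mu(p,y)$ has been constructed for all $p$ and all $\mu$ with $e(\mu)<a_p^n$. Fix $p$, and unroll, using the following objects:
\begin{itemize}
\item $P_0$ consists of $(p,0)$.
\item $P_1$ consists of the pairs $(y,\mu)$ with $e(\mu)<a_p^n$, and of the pairs $(q,\lambda)$ with $e(\lambda)<a_p^{n+1}$, where either $q$ is in the second copy of $\bX$, or $q$ is in the first copy and $\bX^\lambda(p,q)\neq\emptyset$.
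\item $P_2$ consists of the pairs $(y,\mu)$ with $a_p^n\le e(\mu)<a_p^{n+1}$.
\end{itemize}
For $(q,\lambda)$ in $P_1$ with $q$ in the first copy, the required entries $\bW^{\mu-\lambda}(q,y)$ are available, since
\[
e(\mu-\lambda)<a_p^{n+1}-e(\lambda)\le a_q^n .
\]
So only the morphisms from $P_0$ to $P_2$ are missing. The flow category on $P_2$ is empty, or is a translate of one of the truncations in the hypothesis. Lemma \ref{lem:extension} thus supplies $\bW^\mu(p,y)$ for $e(\mu)<a_p^{n+1}$.

This step uses only the data of stage $n$, so it can be carried out for all $p$ at once. For fixed $p$, each bounded range of energies is completed after finitely many steps, so the result is proper.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:framed}]
By Corollary \ref{cor:ring} and Proposition \ref{prop:comparison}, we have $\End(*)\simeq R$. As $*$ is compact, the left adjoint of $\Flow_0(*,-)\colon\Flow_0\to\Mod_R$ is fully faithful. The functor itself is conservative by Proposition \ref{prop:generation}, so it is an equivalence. The corollary follows from \eqref{eq:Rfr}.
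\end{proof}

\subsection{Nontrivial energy}

From now on $\Gamma$ is as in Theorem \ref{thm:novikov}. Given a flow $n$-simplex and $\lambda_1,\dots,\lambda_n\in\Gamma$, add $\lambda_{i+1}+\dots+\lambda_k$ to the labels of the entries from $P_i$ to $P_k$. By \eqref{eq:tanaka}, this defines an action on $\Flow^+_\Gamma$ of the monoidal category with one object and morphisms $\Gamma$. We write $T^\lambda$ for the resulting endomorphisms of the identity functor. Composition with $T^\lambda$ shifts the labels of a bimodule by $\lambda$.

Let $\bK_\lambda$ be the fibre of $T^\lambda\colon *\to *$. By (F3), it has two objects $p$ and $p'$, and its only nonempty entry is a point from $p$ to $p'$ with label $\lambda$.

\begin{lem}\label{lem:truncation}
Suppose that $a=e(\lambda)>0$. Restricting a bimodule to its entries with source $p$ and energy less than $a$ gives an isomorphism
\[
\pi_*\Flow^+_\Gamma(\bK_\lambda,\bY)\cong\pi_*\Flow_0(*,\bY_{<a}).
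\]
\end{lem}

\begin{proof}
The object $p'$ contributes no strata in energies less than $a$, so the map is a well defined homomorphism by (F2).

For surjectivity, we must complete a flow category on the objects of $\bK_\lambda$ and $\bY$, given the entries from $p$ to $\bY$ of energy less than $a$. For injectivity, we are given a bimodule $\bK_\lambda\to\bY$ whose restriction is null. Composing with the identity of $\bK_\lambda$ and using the dictionary, we arrive at the same problem with a second copy of $\bK_\lambda$ in the middle. The initial entries now come from the null-homotopy of the restriction.

In both cases, suppose that the missing entries to $\bY$ are known below energy $na$ for the source $p$, and below energy $(n-1)a$ for the source $p'$. This holds for $n=1$. Unroll, with
\[
P_0=\{(p,0),(p',\lambda)\},\qquad P_2=\{(y,\mu):na\le e(\mu)<(n+1)a\}.
\]
Let $P_1$ consist of the pairs $(y,\mu)$ with $e(\mu)<na$, together with the pairs of energy less than $(n+1)a$ from the middle copy, if there is one. Only the morphisms from $P_0$ to $P_2$ are missing. The flow category on $P_0$ is the cone of an equivalence, so it is zero. Lemma \ref{lem:extension} then gives the data for $n+1$. The union of all stages is proper, as before.
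\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:novikov}]
Truncation commutes with disjoint unions, so $\bK_\gamma$ is compact by Lemma \ref{lem:truncation}. Suppose that $\Flow^+_\Gamma(\bK_\gamma,\bY)\simeq0$. Then $t$ acts invertibly on $\Flow^+_\Gamma(*,\bY)$. So does every $T^\lambda$, since it divides a power of $t$. By Lemma \ref{lem:truncation} and Proposition \ref{prop:generation}, we conclude that $\bY\simeq0$. Thus $\bK_\gamma$ is a compact generator.

Compose the functor of Proposition \ref{prop:comparison} with the inclusion $\Flow_0\to\Flow^+_\Gamma$ and the action of $\Gamma$. After inverting $\beta$, we obtain a ring map
\begin{equation}\label{eq:novikovmap}
R[\Gamma]\to\Flow^+_\Gamma(*,*).
\end{equation}
Hence there is a colimit preserving functor $L\colon\Mod_{R[\Gamma]}\to\Flow^+_\Gamma$ with $L(R[\Gamma])=*$. By construction it intertwines the two actions of $\Gamma$.

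By (F2), the homotopy groups of the target of \eqref{eq:novikovmap} consist of the series $\sum x_\lambda T^\lambda$ with coefficients in $\pi_*R$ which have finitely many terms below each energy. The map is the inclusion of the finite sums. Multiplication by $t$ is injective on both sides, with the same cokernel, so \eqref{eq:novikovmap} is an equivalence modulo $t$.

Let $K$ be the fibre of $t$ on $R[\Gamma]$, so that $LK=\bK_\gamma$. We have just seen that
\[
\map(K,N)\to\Flow^+_\Gamma(\bK_\gamma,LN)
\]
is an equivalence for $N=R[\Gamma]$. Both sides preserve colimits, so it is an equivalence for every module $N$. As $\bK_\gamma$ is a compact generator, this has two consequences. First, $L$ restricts to an equivalence on the localising subcategory generated by $K$, which consists of the $t$-torsion modules. Second, $L$ annihilates the modules on which $t$ is invertible, so it inverts the completion maps $N\to N^\wedge_t$. Completion is an equivalence from torsion modules to complete modules, by the theorem of Dwyer and Greenlees \cite{DG} in the form given in \cite[\S 3]{MNN}. Therefore $L$ restricts to an equivalence on complete modules, and takes $R[\Gamma]^\wedge_t$ to $*$.

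Finally, $\Flow_\Gamma$ has the same objects as $\Flow^+_\Gamma$. Its bimodules and bordisms have labels in $\Pi$, with energies uniformly bounded below \cite[\S 4.2]{AB}. Each of them thus acquires labels in $\Gamma$ after a shift by a large multiple of $\gamma$. By (F2), the natural map
\[
\Flow^+_\Gamma(\bX,\bY)[t^{-1}]\to\Flow_\Gamma(\bX,\bY)
\]
is an isomorphism on homotopy groups.
\end{proof}

\end{document}
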